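# Griffiths' Theorem for Projective Hypersurfaces with Arbitrary Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any projective hypersurface, we express the graded pieces of the Hodge and weight filtrations on the cohomology of the complement and of the Milnor fiber in terms of the Jacobian ideal and the microlocal $V$-filtration. We also extend Macaulay duality and the description of the Kodaira-Spencer map by multiplication to this setting.

## Introduction

Let $f\in R:=\mathbf C[x_0,\dots,x_n]$ be a nonzero homogeneous polynomial of degree $d\ge2$, not necessarily reduced, where $n\ge 2$. Let $Y\subset X:=\mathbf P^n$ be its divisor, $U=X\setminus Y$, and $F_f=f^{-1}(1)$. Let $J\subset R$ be generated by the partial derivatives $f_j$. Cohomology has complex coefficients, and $H^j(F_f)_\lambda$ is the $\lambda$-eigenspace of the monodromy, so that $H^j(F_f)_1=H^j(U)$. To a positive integer $k$ we attach
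$$\alpha=k/d,\qquad \lambda=\exp(-2\pi\sqrt{-1}\,\alpha),\qquad p=[n+1-\alpha].\tag{0.1}$$
For smooth $Y$, the theorems of Griffiths [7] and Steenbrink [21] give
$$\mathrm{Gr}_F^pH^n(F_f)_\lambda=(R/J)_{k-n-1}.\tag{0.2}$$

For singular reduced $Y$, Dimca and Saito [4, Thm. 1] described the pole order filtration $P$ on $H^n(U)$ by the Brieskorn module modulo torsion, and identified $F^{n-q}H^n(U)$ with the image of $\Gamma(X,F_q\,\omega_X(*Y))$. In particular $F^{n-q}=P^{n-q}$ for $q\le\alpha_Y-1$. Here $\alpha_Y$ is the smallest root of the polynomials $b_h(-s)/(1-s)$, where $b_h$ is the Bernstein-Sato polynomial of a local equation $h$ of $Y$.

Formulas resembling (0.2) have since been found in limited ranges. Dimca, Saito and Wotzlaw [6, Thm. 2.2] treated $\mathrm{Gr}_F^{n-q}H^n(U)$ for $q\le[\alpha_Y]$. Formula (0.2) itself holds for $\alpha\le\alpha_Y$ by [5, 2.10], and the range $\alpha\le1$ is governed by multiplier ideals [16]. For ordinary double points, Wotzlaw conjectured a formula involving powers of the ideal of the singular points. Its variant with symbolic powers is proved in [5], [6], except when $n$ is odd and $[n/2]<q<[n/2]+[d/2]$. Recently Kim and Tenie [9, Prop. 2.1] recast [4] as a presentation of $\mathrm{Gr}_FH^n(U)$ by the Hodge ideals of [11]. Its relations $f\partial_jg-qgf_j$ involve derivatives of $g$, so it is not a quotient of ideals.

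We give a formula with no restriction on the singularities, the Hodge level, the eigenvalue or the cohomological degree. In place of the Hodge ideals we use Saito's microlocal $V$-filtration $\widetilde V$ on $\mathcal O_X$ ([15], [17]), whose members are the higher multiplier ideals of [18]; see (1.1). Set
$$I^\alpha=\bigoplus_e\Gamma(X,\widetilde V^\alpha\mathcal O_X(e))\subset R,\qquad I^{>\alpha}=I^{\alpha+\varepsilon}\quad(0<\varepsilon\ll1).$$
These ideals are defined by local conditions at the singular points of $Y$. We have $JI^{\alpha-1}\subset I^\alpha$, and $I^\alpha=R$ exactly when $\alpha\le\alpha_Y$. Let $\Omega^\bullet$ be the polynomial forms on $\mathbf A^{n+1}$, with $\deg x_j=\deg dx_j=1$. Define a complex $K_k$ of finite dimensional vector spaces, with differential $df\wedge$, by
$$K_k^{-i}=(I^{\alpha-i}\,\Omega^{n+1-i})_{k-id}.$$

**Theorem 1.** *With the notation (0.1), there are canonical isomorphisms*
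$$\mathrm{Gr}_F^p\widetilde H^{n-i}(F_f)_\lambda=H^{-i}K_k$$
*for all $k\ge1$ and $i\ge 0$. In particular,*
$$\mathrm{Gr}_F^pH^n(F_f)_\lambda=(I^\alpha/JI^{\alpha-1})_{k-n-1},$$
$$\mathrm{Gr}_F^{n-q}H^n(U)=(I^{q+1}/JI^{q})_{(q+1)d-n-1}\qquad(q\ge0).$$

For $i=0$ the isomorphism is given by explicit differential forms, see (2.6.1). Examples, including non-isolated singularities, are in (2.7).

The weight filtration can be read from the same complex. The local monodromy filtrations define ideals $I^{>\alpha}\subset I^{\alpha,\ell}\subset I^\alpha$, increasing with $\ell\in\mathbf Z$, see (1.1). Put $w=n+1$ if $\lambda=1$, and $w=n$ otherwise.

**Theorem 2.** *(i) We have $W_{w-1}H^n(F_f)_\lambda=0$. For $\ell\ge0$, the subspace $\mathrm{Gr}_F^pW_{w+\ell}H^n(F_f)_\lambda$ is the image of $(I^{\alpha,\ell-1})_{k-n-1}$. For $\ell=0$ it is also the image of $(I^{>\alpha})_{k-n-1}$.*

*(ii) For $i>0$ and $\ell\in\mathbf Z$, the subspace $\mathrm{Gr}_F^pW_{w+\ell-i}\widetilde H^{n-i}(F_f)_\lambda$ consists of the classes of the cocycles in $K_k^{-i}$ with coefficients in $I^{\alpha-i,\ell}$.*

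Let $\nabla f=(f_0,\dots,f_n)$ be the gradient map, and $\mathrm{Hess}$ its Jacobian determinant. Macaulay duality takes the following form.

**Theorem 3.** *Let $k,k'\ge1$ satisfy $k+k'=(n+1)d$, and put $\beta=k'/d$. For $g\in (I^{>\alpha})_{k-n-1}$ and $g'\in (I^\beta)_{k'-n-1}$, the number*
$$\langle g,g'\rangle=\sum_{\nabla f(x)=y}\frac{g(x)g'(x)}{\mathrm{Hess}(x)}$$
*is independent of the general point $y\in\mathbf C^{n+1}$. It defines a perfect pairing*
$$(I^{>\alpha}/JI^{>\alpha-1})_{k-n-1}\times(I^\beta/JI^{\beta-1})_{k'-n-1}\to\mathbf C.$$

For smooth $Y$ this is the Grothendieck residue pairing. For isolated singularities, a self-duality of $J^{\rm sat}/J$ is known ([19], [22]; see also [9, §3]), but it concerns different spaces, see (4.5).

Let $H^{n-1}_{\rm prim}(Y)$ be the cokernel of $H^{n-1}(X)\to H^{n-1}(Y)$. It equals $H^n_c(U)$. So Theorems 1 and 3 and Poincaré duality give
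$$\mathrm{Gr}_F^{n-1-q}H^{n-1}_{\rm prim}(Y)=(I^{>q+1}/JI^{>q})_{(q+1)d-n-1}\qquad(0\le q<n).\tag{0.3}$$
For $q=0$ and reduced $Y$, this is the description by the adjoint ideal in [4, Thm. 2].

Finally, let $f$ be a member of a one-parameter family which is equisingular in the sense of (5.1), and let $\dot f$ be the derivative with respect to the parameter.

**Theorem 4.** *We have $\dot fI^\alpha\subset I^{\alpha+1}$. Under Theorem 1, the map*
$$\mathrm{Gr}_F^pH^n(F_f)_\lambda\to \mathrm{Gr}_F^{p-1}H^n(F_f)_\lambda$$
*induced by the Gauss-Manin connection is multiplication by $-\alpha\dot f$.*

In [4, Thm. 4.5] this map was computed only after passing to $\mathrm{Gr}_P$, for $\lambda=1$, and assuming that $P$ has constant rank. The one-nodal case is in [9, Prop. 2.4]; see also [6, 4.5].

The proofs take place on the affine cone, where the vanishing cycle module of $f$ is monodromic. Our main tool is a theorem of Chen and Dirks [2] on such modules. It implies that the origin imposes no condition on the microlocal $V$-filtration in the degrees which carry the Milnor cohomology.

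Section 1 collects the properties of the $V$-filtration that we need. Theorems 1, 2, 3 and 4 are proved in Sections 2, 3, 4 and 5 respectively.

## 1. Microlocal $V$-filtration

**1.1.** We recall some facts from [15, §2] and [17, §1]. Let $h$ be a nonconstant function on a smooth variety of dimension $m$. Put
$$B_h=\mathcal O[\partial_t]\subset\widetilde B_h=\mathcal O[\partial_t,\partial_t^{-1}].$$
A vector field $v$ and the variable $t$ act by
$$v(g\partial_t^j)=v(g)\partial_t^j-v(h)g\partial_t^{j+1},\qquad t(g\partial_t^j)=hg\partial_t^j-jg\partial_t^{j-1}.\tag{1.1.1}$$
Let $F$ be the filtration by the degree in $\partial_t$, and $\tau$ the symbol of $\partial_t$. Let $V$ be the Kashiwara-Malgrange filtration of $B_h$, indexed so that $N:=\partial_tt-\alpha$ is nilpotent on $\mathrm{Gr}_V^\alpha$. The filtration $V$ on $\widetilde B_h$ is given by
$$V^\alpha\widetilde B_h=V^\alpha B_h\oplus F_{-1}\widetilde B_h\ \ (\alpha\le1),\qquad V^{\alpha+j}\widetilde B_h=\partial_t^{-j}V^\alpha\widetilde B_h\ \ (j\in\mathbf Z).$$
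Define $\widetilde V^\alpha\mathcal O=\mathrm{Gr}^F_0V^\alpha\widetilde B_h$. Then
$$\mathrm{Gr}^F_jV^\alpha\widetilde B_h=(\widetilde V^{\alpha+j}\mathcal O)\tau^j,\qquad(\partial h)\,\widetilde V^{\alpha}\mathcal O\subset\widetilde V^{\alpha+1}\mathcal O,\tag{1.1.2}$$
where $(\partial h)$ is the Jacobian ideal.

Set $M^\alpha=\mathrm{Gr}_V^\alpha\widetilde B_h$. Up to a shift of $F$, this is the $\lambda$-part of the mixed Hodge module $\varphi_h\mathbf Q[m-1]$. Let $W'$ be the monodromy filtration of $N$ on $M^\alpha$, centered at $0$. The weight filtration is $W'$ recentered at $m$ if $\lambda=1$, and at $m-1$ otherwise.

Let $\widetilde V^{\alpha,\ell}\mathcal O\subset\widetilde V^\alpha\mathcal O$ be the inverse image of $\mathrm{Gr}^F_0W'_\ell M^\alpha$ (compare [18]). All these ideals commute with smooth pull-back. They do not change if $h$ is multiplied by a unit $u$, since the substitution $t\mapsto ut$ preserves $F$, $V$ and $\partial_tt$ on $B_h$. So $Y$ defines ideals $\widetilde V^\alpha\mathcal O_X$ and $\widetilde V^{\alpha,\ell}\mathcal O_X$. We put $I^{\alpha,\ell}=\bigoplus_e\Gamma(X,\widetilde V^{\alpha,\ell}\mathcal O_X(e))$.

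**1.2.** From now on we take $h=f$ on $Z=\mathbf A^{n+1}$, write $B,\widetilde B$ for $B_f,\widetilde B_f$, and identify sheaves on $Z$ with their global sections. Let $D$ be the Weyl algebra and $\mathfrak m=(x_0,\dots,x_n)$.

Locally on $Z\setminus\{0\}$, the function $f$ is a unit times the pull-back of a local equation of $Y$. Hence $I^\alpha$ and $I^{\alpha,\ell}$ are the $\mathfrak m$-saturations of $\widetilde V^\alpha R$ and $\widetilde V^{\alpha,\ell}R$.

Put $\theta=\sum_j\partial_jx_j\in D$ and $\widetilde B_k=\bigoplus_jR_{k+jd-n-1}\,\partial_t^j$. By (1.1.1) and Euler's identity,
$$\theta+d\,\partial_tt=k\quad\text{on }\widetilde B_k.\tag{1.2.1}$$
Thus each $V^\beta\widetilde B$ is graded, and the degree $k$ part of $M^\beta$ is the generalized eigenspace of $\theta$ with eigenvalue $k-\beta d$.

**1.3.** Put $s=-\partial_tt$ and $L=B[f^{-1}]=R[f^{-1},s]f^s$. Here $t$ acts by the substitution $s\mapsto s+1$. Let $L^a=V^aL$, so that $L^a=V^aB$ for $a>0$. We have
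$$tL^a=L^{a+1},\qquad s+a\ \text{ is nilpotent on }L^a/L^{>a}.\tag{1.3.1}$$
By the uniqueness of $V$ [12, 3.1.2], any exhaustive, discrete, left continuous decreasing filtration of $L$ by finitely generated $D[s]$-modules satisfying (1.3.1) is this one.

We filter $L$ by the degree in $s$, or equivalently in $\partial_t$, and again write $F$. Put $G^a=\mathrm{Gr}^FL^a\subset R[f^{-1},\tau]$. Since $t$ is a filtered automorphism, $G^{a+1}=fG^a$. For $0<b\le1$ we have
$$G^b=\bigoplus_{j\ge0}(\widetilde V^{b+j}R)\tau^j,\qquad G^{>1-b}=\bigoplus_{j\ge0}(\widetilde V^{>1-b+j}R)\tau^j.\tag{1.3.2}$$
The ring $\mathrm{Gr}^FD=\mathbf C[x,\xi]$ acts through the Rees algebra $\mathcal R=R[J\tau]$, with $\xi_j\mapsto-f_j\tau$.

**1.4. Lemma.** *Each $G^a$ is a finitely generated Cohen-Macaulay $\mathcal R$-module of dimension $n+2$. For fixed $e$, we have $(\widetilde V^\beta R)_e=0$ for $\beta\gg0$.*

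*Proof.* The quotient $G^a/fG^a$ is a finite successive extension of modules isomorphic to $\mathrm{Gr}^F\mathrm{Gr}_V^bB$ with $0<b\le1$. These come from the nearby cycle Hodge module. So they are finitely generated, and are zero or Cohen-Macaulay of dimension $n+1$, by [12, 5.1.13].

The module $G^a$ is graded by the degree in $x$ and is bounded below, and $f$ is a nonzerodivisor of positive degree. The graded Nakayama lemma gives finite generation, and the Cohen-Macaulay property follows. Finite generation of $G^1$ gives $\widetilde V^{j+1}R=J\widetilde V^jR$ for large integers $j$. Since $J\subset\mathfrak m$, the last assertion follows. ∎

## 2. Hodge filtration

**2.1. Monodromic modules.** Let $(M,F)$ underlie a mixed Hodge module on $Z$ which is monodromic. This means that $M$ is the sum of the generalized eigenspaces $M_\chi$ of $\theta$. The filtration $F$ is compatible with this decomposition [2]. The de Rham complex is the direct sum of the complexes
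$$\mathrm{DR}(M)_\chi=[\,M_{\chi+n+1}\to\cdots\to M_{\chi+1}^{\oplus(n+1)}\to M_\chi\,],$$
placed in degrees $-n-1,\dots,0$. Its subcomplex $F_r$ has coefficients in $F_{r-i}M$ in degree $-i$. Let $i_0$ be the inclusion of the origin. In this situation, Theorems 1.1 and 1.2 of [2] (see also [3]) say the following.

- The complex $\mathrm{DR}(M)_\chi$ is filtered acyclic for $\chi<0$, and represents $i_0^*(M,F)$ for $\chi=0$.
- The Koszul complex $[M_\chi\to M_{\chi+1}^{\oplus(n+1)}\to\cdots\to M_{\chi+n+1}]$ of $x_0,\dots,x_n$ is filtered acyclic for $\chi>0$, and represents $i_0^!(M,F)$ for $\chi=0$.

In particular, both complexes are strict for $\chi=0$. We suppress the usual shift of $F$ by $n+1$. We apply these results to subquotients of $M^\alpha$ by taking eigenspaces of the semisimple part of the monodromy.

Let $\Gamma_{\mathfrak m}M$ be the largest submodule of $M$ supported at $0$. Such a module is generated by its part with $\chi=0$, and has no part with $\chi>0$.

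**2.2. Proposition.** *(a) For $\chi>0$, the space $\mathrm{Gr}^FM_\chi$ contains no nonzero $\mathfrak m$-torsion element of $\mathrm{Gr}^FM$. The $\mathfrak m$-torsion in $\mathrm{Gr}^FM_0$ is $\mathrm{Gr}^F(\Gamma_{\mathfrak m}M)_0$.*

*(b) The complex $\mathrm{DR}(M)_\chi$ is acyclic for $\chi\ne0$. The filtration induced by $F$ on $H^i\mathrm{DR}(M)_0=H^i(Z,M)$ is the Hodge filtration.*

*(c) The image of $H^i(Z,W_mM)$ in $H^i(Z,M)$ is $W_{m+i}H^i(Z,M)$.*

*Proof.* (a) By (2.1), the map $(x_j):\mathrm{Gr}^FM_\chi\to(\mathrm{Gr}^FM_{\chi+1})^{\oplus(n+1)}$ is injective for $\chi>0$. This gives the first assertion, and shows that the torsion for $\chi=0$ is the kernel of this map. By strictness, the kernel is $\mathrm{Gr}^F(\Gamma_{\mathfrak m}M)_0$.

(b) The Lie derivative along the Euler field is homotopic to zero. It acts on $\mathrm{DR}(M)_\chi$ as $\chi$ plus a locally nilpotent operator, which gives the acyclicity.

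Since $M$ is monodromic, the morphism of mixed Hodge structures $H^i(Z,M)\to H^ii_0^*M$ is bijective. By (2.1), the two filtrations in (b) therefore have the same dimensions. The Hodge filtration is defined by a filtered de Rham complex on a compactification of $Z$. Restricting to $Z$ and projecting to $\chi=0$, we see that it is contained in the other filtration. So they agree.

(c) If $M$ is pure of weight $m$, then $H^i(Z,M)$ has weights $\ge m+i$ and $H^ii_0^*M$ has weights $\le m+i$, see [14, 4.5]. So both are pure. In general, it follows that $H^i(Z,W_mM)$ has weights $\le m+i$, and $H^i(Z,M/W_mM)$ has weights $>m+i$. The long exact sequence gives (c). ∎

**2.3. Milnor cohomology.** Let $C=\mathrm{DR}(\widetilde B)$, with the filtrations $F$ and $V$. It is the direct sum of the complexes $C_k$ with
$$C_k^{-i}=\bigoplus_j(\Omega^{n+1-i})_{k+jd}\,\partial_t^j.$$
For $k\ge1$ we use the standard isomorphism (see [5, 1.2])
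$$H^{-i}C_k=\widetilde H^{n-i}(F_f)_\lambda,\tag{2.3.1}$$
normalized as follows.

The Gauss-Manin system $\mathcal H=H^{-i}\mathrm{DR}(B)$ is graded, and $\partial_tt=k/d$ on $\mathcal H_k$ by (1.2.1). Evaluation at $t=1$ identifies $\mathcal H_k$ with $H^{n-i}(F_f)_\lambda$. By the Poincaré lemma applied to $\mathrm{DR}(\widetilde B/B)_k$, the map $\mathcal H_k\to H^{-i}C_k$ is bijective, except that it kills the constants when $i=n$ and $\lambda=1$. This gives (2.3.1).

With this normalization, $\partial_t:H^{-i}C_{k+d}\to H^{-i}C_k$ is multiplication by $k/d$. Put $dx=dx_0\wedge\cdots\wedge dx_n$, and let $\eta_0$ be its contraction with $\frac1d\sum_j x_j\partial_j$. The class of $g\,dx$ corresponds to that of $g\,dx/df=g\eta_0|_{F_f}$.

**2.4. Proposition.** *(a) The complex $V^\gamma C_k$ is filtered acyclic for $\gamma>k/d$.*

*(b) With the notation (0.1), the maps*
$$C_k\leftarrow V^\alpha C_k\to\mathrm{DR}(M^\alpha)_0$$
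*are quasi-isomorphisms, and the second is a filtered quasi-isomorphism. The resulting isomorphism $\widetilde H^{n-i}(F_f)_\lambda=H^{-i}(Z,M^\alpha)$ preserves $W$ and identifies $F^{p-r}$ with $F_r$.*

*Proof.* By (1.2.1),
$$\mathrm{Gr}_V^\beta C_k=\mathrm{DR}(M^\beta)_{k-\beta d}.$$
This is filtered acyclic for $\beta>k/d$ by (2.1), and acyclic for $\beta<k/d$ by (2.2)(b). The complex $F_rC_k$ is finite dimensional, and $F_rV^\beta C_k=0$ for $\beta\gg0$ by (1.1.2) and Lemma 1.4. This proves (a). Since $V$ is exhaustive, the first assertion of (b) follows as well.

The last assertion is the usual comparison of the two mixed Hodge structures on the Milnor cohomology of a homogeneous polynomial (cf. [5, 1.5]). We check that our map realizes it. After applying a power of $\partial_t$, we may assume $0<\alpha\le1$, so that $p=n$.

The variation $H^{n-i}(f^{-1}(t))$ becomes constant on the covering $t=z^d$, by scaling. So evaluation at $t=1$ identifies the limit filtrations on $\mathcal H_k=\mathrm{Gr}_V^\alpha\mathcal H$ with Deligne's filtrations on $H^{n-i}(F_f)_\lambda$. Here the step $F_0$, which is that of the forms without $\partial_t$, corresponds to $F^n$. Base change and the canonical map from nearby to vanishing cycles give morphisms of mixed Hodge structures
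$$\psi_tH^{-i}f_*\mathbf Q_Z[n+1]\to H^{-i}(Z,\psi_f\mathbf Q[n])\to H^{-i}(Z,\varphi_f\mathbf Q[n]).$$
On the $\lambda$-parts, the composite is computed by representing a class in $V^\alpha\mathrm{DR}(B)$ and taking its image in $\mathrm{DR}(M^\alpha)$. So it induces our isomorphism, and strictness gives the assertion. ∎

**2.5. Corollary.** *For $\gamma\in\mathbf Q$ and $e\ge0$ we have:*

*(a) $(\widetilde V^\gamma R)_e=(I^\gamma)_e$ if $e+n+1\ge\gamma d$.*

*(b) $(\widetilde V^{\gamma,\ell} R)_e=(I^{\gamma,\ell})_e$ and $(\widetilde V^{>\gamma} R)_e=(I^{>\gamma})_e$ if $e+n+1>\gamma d$.*

*(c) $(\widetilde V^\gamma R)_e=(J\widetilde V^{\gamma-1}R)_e$ if $e+n+1<\gamma d$.*

*Proof.* The module $R/\widetilde V^\gamma R$ has a finite filtration with quotients $\mathrm{Gr}^F_0M^\beta$, where $\beta<\gamma$. In such a quotient, polynomials of degree $e$ have $\chi=e+n+1-\beta d$. This is positive in case (a). By (2.2)(a), the module has no $\mathfrak m$-torsion in degree $e$, which proves (a).

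In (b) there is one more quotient, $\mathrm{Gr}^F_0(M^\gamma/W'_\ell M^\gamma)$ or $\mathrm{Gr}^F_0M^\gamma$, and again $\chi>0$. Assertion (c) is the vanishing of $H^0\mathrm{Gr}^F_0V^\gamma C_{e+n+1}$, given by (2.4)(a). ∎

**2.6. Proof of Theorem 1.** By (2.4) and the strictness in (2.1),
$$\mathrm{Gr}_F^p\widetilde H^{n-i}(F_f)_\lambda=H^{-i}\mathrm{Gr}^F_0V^\alpha C_k.$$
By (1.1.2), the complex on the right has differential $-df\wedge$, and its term of degree $-i$ is
$$(\widetilde V^{\alpha-i}R\cdot\Omega^{n+1-i})_{k-id}.$$
The coefficients of these forms have degree $e$ with $e+n+1=(\alpha-i)d+i$. By (2.5)(a), we may replace $\widetilde V^{\alpha-i}R$ with $I^{\alpha-i}$. The complex is therefore $K_k$, up to the sign of the differential. ∎

For $i=0$ the isomorphism can be written down. Let $\alpha=a+q$ with $0<a\le1$ and $q\in\mathbf N$, and put $c_j=a(a+1)\cdots(a+j-1)$. Given $g\in(I^\alpha)_{k-n-1}$, choose $u=\sum_{j=0}^qg_j\partial_t^j$ in $V^aB\cap\widetilde B_{ad}$ with $g_q=g$. Applying (2.3) to $\partial_t^{-q}u\,dx$, we find that $g$ corresponds to the class of
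$$\frac1{c_q}\sum_{j=0}^qc_j\,\frac{g_j\,\eta_0}{f^{a+j}}\ \in\ F^pH^n(F_f)_\lambda.\tag{2.6.1}$$
This is Griffiths' form $g\eta_0/f^\alpha$, corrected by terms with poles of lower order.

**2.7. Remarks.** (i) Suppose a local equation $h$ is weighted homogeneous of degree $1$ for weights $w_j$, has an isolated singularity, and contains a pure power of each variable. By [17, 2.2–3],
$$\widetilde V^\alpha\mathcal O=\sum_{j\ge0}(\partial h)^j\,\mathcal O^{\ge\alpha-j},$$
where $\mathcal O^{\ge\beta}$ is generated by the monomials $y^\nu$ with $\sum_j(\nu_j+1)w_j\ge\beta$. At an ordinary double point this is the $\lceil\alpha-n/2\rceil$-th power of the maximal ideal. So Conjecture 2 of [5] is a special case of Theorem 1.

(ii) Suppose $Y$ is reduced with normal crossings, so that locally $h=y_1\cdots y_r$. Since $b_h(s)=(s+1)^r$, we have $V^aB_h=\mathcal D\cdot1$ for $0<a\le1$. The graded module of its order filtration is a quotient of
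$$\mathcal O[\xi]/(y_2\xi_2-y_1\xi_1,\dots,y_r\xi_r-y_1\xi_1,\ \xi_{r+1},\dots,\xi_n).$$
This is a domain of dimension $n+1$, so its surjection onto the Rees algebra of $(\partial h)$ is bijective. Hence the order filtration is $F$, and $\widetilde V^{a+q}\mathcal O=(\partial h)^q$. Theorem 1 becomes
$$\mathrm{Gr}_F^{n-q}H^n(U)=\bigl((J^q)^{\rm sat}/J\,(J^{q-1})^{\rm sat}\bigr)_{(q+1)d-n-1}\qquad(q\ge1).$$

(iii) The Hodge ideals $\mathcal I_q$ cannot be substituted for $\widetilde V^{q+1}\mathcal O_X$ in Theorem 1. Take $h=y_1^2+y_2^3$, with weights $3$ and $2$. By [4, Thm. 3], we have $y_1y_2\in\mathcal I_1$, while the part of weight $8$ in $\mathcal I_2$ is spanned by $y_2^4-3y_1^2y_2$. So $(\partial h)\mathcal I_1\not\subset\mathcal I_2$.

## 3. Weight filtration

**3.1.** Put $M=M^\alpha$, so that $W_{w+\ell}M=W'_\ell M$. Set
$$T=H^0(Z,M)=M_0\Big/\sum_j\partial_jM_1,\qquad T'=H^0(Z,\Gamma_{\mathfrak m}M)=(\Gamma_{\mathfrak m}M)_0.$$
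We have $T=H^0i_0^*M$ and $T'=H^0i_0^!M$. These correspond to the largest quotient and the largest submodule of $M$ supported at $0$. By (2.4), $T=H^n(F_f)_\lambda$.

The unipotent and the non-unipotent parts of $\varphi_f\mathbf Q[n]$ are self-dual up to the Tate twist by $w$. Up to sign, this duality polarizes the primitive part $\mathrm{Ker}(N:\mathrm{Gr}^W_w\to\mathrm{Gr}^W_{w-2})$, see [12, 5.2] and [14, 2.6]. In particular, there is a perfect pairing
$$\mathrm{Gr}_F^pT'\times\mathrm{Gr}_F^{w-p}H^n(F_f)_{\bar\lambda}\to\mathbf C.\tag{3.1.1}$$
For $\ell\ge0$, let $M^{[\ell]}\subset M$ be the inverse image of $\Gamma_{\mathfrak m}(M/W'_{\ell-1}M)$.

**3.2. Lemma.** *We have $W_{w-1}T=0$. The image of $H^0(Z,M^{[\ell]})$ in $T$ is $W_{w+\ell}T$, and the image of $T'$ is $W_wT$.*

*Proof.* By (1.2.1), $\theta=-dN$ on $M_0$. So $N$ vanishes on both $T$ and $T'$. Since $W'_{-1}M\subset NM$, (2.2)(c) gives $W_{w-1}T=0$.

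Decompose $\mathrm{Gr}^{W'}_mM=Q_m\oplus Q'_m$ by strict support, where $Q_m$ is the summand supported at $0$. We claim that $M^{[\ell]}\subset W'_\ell M$. Otherwise $\mathrm{Gr}^{W'}_mM^{[\ell]}$ is a nonzero submodule of $Q_m$ for some $m>\ell$. Choose $u\in (W'_mM^{[\ell]})_0$ with nonzero class $\bar u\in Q_m$. Since $m\ge1$, the element $N\bar u\in Q_{m-2}$ is nonzero. On the other hand,
$$-dNu=\sum_j\partial_j(x_ju),\qquad x_ju\in (W'_{\ell-1}M)_1\subset (W'_{m-2}M)_1.$$
The component of $x_ju$ in $Q_{m-2}$ vanishes, since $(Q_{m-2})_1=0$. Hence $N\bar u=0$. This contradiction proves the claim.

It follows that $W'_\ell M/M^{[\ell]}=Q'_\ell$. This module has no nonzero quotient supported at $0$, so $H^0(Z,Q'_\ell)=0$. Thus $M^{[\ell]}$ and $W'_\ell M$ have the same image in $T$, which is $W_{w+\ell}T$ by (2.2)(c).

Since $\Gamma_{\mathfrak m}M\subset M^{[0]}$, the image of $T'$ lies in $W_wT=\mathrm{Gr}^W_wT$. If $\lambda\ne1$, take the sum over all eigenvalues different from $1$. Under duality, the map $\mathrm{Gr}^W_wT'\to\mathrm{Gr}^W_wT$ is the restriction to $\mathrm{Gr}^W_wT'$ of the pairing on $\mathrm{Gr}^W_wM$. As $NT'=0$, this is the restriction of a polarization to a Hodge substructure of the primitive part. It is therefore nondegenerate, and the map is bijective. ∎

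**3.3. Proof of Theorem 2.** (i) By (2.5)(a), the space $(I^\alpha)_{k-n-1}$ maps onto $\mathrm{Gr}^F_0M_0$ with kernel $(\widetilde V^{>\alpha}R)_{k-n-1}$. The image of $(I^{\alpha,\ell-1})_{k-n-1}$ consists of the elements which become $\mathfrak m$-torsion in $\mathrm{Gr}^F_0(M/W'_{\ell-1}M)$. By (2.2)(a), this image is $\mathrm{Gr}^F_0(M^{[\ell]})_0$. In the same way,
$$(I^{>\alpha}/\widetilde V^{>\alpha}R)_{k-n-1}=\mathrm{Gr}^F_0(\Gamma_{\mathfrak m}M)_0=\mathrm{Gr}_F^pT'.\tag{3.3.1}$$
The assertion now follows from Lemma 3.2, (2.2)(b) and the strictness of morphisms of mixed Hodge structures.

(ii) Let $C'\subset V^\alpha C_k$ be the inverse image of $\mathrm{DR}(W'_\ell M)_0$. By (2.4)(a), it is filtered quasi-isomorphic to that complex. By (2.2)(b,c) and strictness, the image of $H^{-i}\mathrm{Gr}^F_0C'$ in $H^{-i}K_k$ is $\mathrm{Gr}_F^pW_{w+\ell-i}$. The term of degree $-i$ of $\mathrm{Gr}^F_0C'$ consists of the forms in $K_k^{-i}$ with coefficients in $\widetilde V^{\alpha-i,\ell}R$. For $i>0$, (2.5)(b) allows us to replace this ideal with $I^{\alpha-i,\ell}$. ∎

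## 4. Duality

**4.1.** Let $\Sigma=\mathrm{Spec}\,\mathcal R$. We regard its canonical module $\omega_\Sigma$ as a module of rational $(n+2)$-forms, as in [10]. It satisfies Serre's condition $S_2$. The next proposition is a version over $D[s]$ of Saito's compatibility of $F$ and $V$ with duality ([12, 5.1.13], [13]). We prove it in the explicit form that we need.

**4.2. Proposition.** *For $b\in\mathbf Q$,*
$$G^{>1-b}=\{u\in R[f^{-1},\tau]\mid u\,G^b\,dx\wedge d\tau\subset\omega_\Sigma\}.$$

*Proof.* Give $s$ order $1$, and put $A=\mathrm{Gr}^FD[s]=\mathbf C[x,\xi,s]$. Then $\Sigma$ is a subvariety of codimension $n+1$ in $\mathrm{Spec}\,A$, on which $s=-f\tau$. Let
$$E^b=\mathrm{Ext}^{n+1}_{D[s]}(L^b,D[s]),$$
made into a left module by means of $dx$. By Lemma 1.4, $\mathrm{Ext}^j_A(G^b,A)=0$ for $j\ne n+1$. So the dual of a filtered free resolution of $L^b$ is strict, and $E^b$ has a good filtration with
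$$\mathrm{Gr}^FE^b=\mathrm{Ext}_A^{n+1}(G^b,A)=\mathrm{Hom}_{\mathcal R}(G^b,\omega_\Sigma).$$
This module has no $f$-torsion. Hence $E^b$ embeds strictly into $E:=E^b[f^{-1}]$, which does not depend on $b$.

On $\{f\ne0\}$, the module $L$ has the Koszul resolution associated with the operators $\partial_j-sf_j/f$. It gives $E=R[f^{-1},s]f^{-s}$, and the symbol of $f^{-s}$ is the homomorphism
$$1\mapsto\pm\, dx\wedge ds=\mp f\,dx\wedge d\tau.$$
Identify $E$ with $L$, as a $D$-module, by the substitution $s\mapsto-s-1$. Then $f^{-s}$ becomes $f\cdot f^s$. Up to sign, a homogeneous $u\in\mathrm{Gr}^FL$ thus corresponds to multiplication by $u\,dx\wedge d\tau$. So $\mathrm{Gr}^FE^b$ is the right-hand side of the proposition, and it remains to show that $E^b=L^{>1-b}$.

The $E^b$ increase with $b$. The quotient $E^{b+\varepsilon}/E^b$ embeds into $\mathrm{Ext}_{D[s]}^{n+2}(L^b/L^{>b},D[s])$. After the substitution, it is therefore killed by a power of $s+1-b$.

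By transport of structure, $t$ induces a $D$-linear bijection $t'$ of $E$ with $t'E^b=E^{b+1}$. After the substitution it satisfies $t's=(s-1)t'$. Thus $tt'$ is a $D[s]$-linear automorphism of $L$. Every such endomorphism is multiplication by an element of $\mathbf C[s]$, so $tt'$ is a nonzero constant. Hence $tE^{b+1}=E^b$.

Finally, the $E^b$ exhaust $L$, since each contains $R[s]f^{s+m}$ for some $m$. So $a\mapsto E^{1-a+\varepsilon}$ satisfies the conditions characterizing $L^a$ in (1.3). Therefore $E^b=L^{>1-b}$. ∎

**4.3. Residues.** The functions $y_j=f_j\tau$ embed $\Sigma$ into $Z\times\mathbf A^{n+1}$, and $\Sigma$ is stable under scaling $x$ and $y$ separately. Put $\Sigma_0=\Sigma\cap\{x=0\}$. It is isomorphic to the image of $\Sigma$ in $\mathbf A^{n+1}$.

Assume that $\mathrm{Hess}\ne0$. Then $\Sigma_0=\mathbf A^{n+1}$ is a divisor in $\Sigma$. The geometric generic fiber of $\Sigma\to\mathbf A^{n+1}$ is the union of the lines spanned by the solutions of $\nabla f(x)=y$, and each line contains $d-1$ solutions. For a rational $(n+2)$-form $\sigma$, let $\mathrm{Res}\,\sigma\in\mathbf C(y)$ be the sum of the residues of $\sigma/dy$ at the origins of these lines, where $dy=dy_0\wedge\cdots\wedge dy_n$.

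Let $\sigma=c\,\tau^mdx\wedge d\tau$ with $c\in R_e$. We need three facts.

(a) *We have $\mathrm{Res}\,\sigma=0$ unless $e+n+1=(m+1)(d-1)$. In that case*
$$\mathrm{Res}\,\sigma=-\sum_{\nabla f(x)=y}c(x)/\mathrm{Hess}(x).$$

Indeed, $dy\wedge d\tau=\tau^{n+1}\mathrm{Hess}\;dx\wedge d\tau$. On the line $x=zx^0$ with $\nabla f(x^0)=y$, we have $\tau=z^{1-d}$, and so
$$\frac{\sigma}{dy}=(1-d)\,\frac{c(x^0)}{\mathrm{Hess}(x^0)}\,z^{\,e+n+1-(m+1)(d-1)}\,\frac{dz}z.$$

(b) *If $\sigma$ is a section of $\omega_\Sigma$ outside $\Sigma_0$, then $\mathrm{Res}\,\sigma$ is a homogeneous polynomial of degree $m-n$ in $y$. In particular, it vanishes for $m<n$.*

By (a), we may assume that $\sigma$ is invariant under scaling $x$ with $y$ fixed. This action makes $\Sigma\setminus\Sigma_0$ a $\mathbf C^*$-bundle over a closed subvariety $\Sigma'$ of $X\times\mathbf A^{n+1}$. Then $\sigma=\sigma'\wedge dz/z$, where $z$ is a local fiber coordinate and $\sigma'$ is a global section of $\omega_{\Sigma'}$. The form $(\mathrm{Res}\,\sigma)\,dy$ is the trace of $\sigma'$ under the proper generically finite map $\Sigma'\to\mathbf A^{n+1}$, so it is regular [10]. Scaling $y$ gives the degree.

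(c) *A form $\sigma$ as in (b) belongs to $\omega_\Sigma$ if and only if $\mathrm{Res}(r\sigma)=0$ for all $r\in\mathcal R$.*

By the condition $S_2$, membership can be tested at the generic point of $\Sigma_0$. There the assertion is Rosenlicht's description of the dualizing sheaf of a reduced curve [20, Ch. IV], applied to the generic fiber.

**4.4. Proof of Theorem 3.** By (2.5)(c,b),
$$(\widetilde V^{>\alpha}R)_{k-n-1}=(JI^{>\alpha-1})_{k-n-1}.\tag{4.4.1}$$
Since $w-p=[n+1-\beta]$, it follows from (3.3.1), (3.1.1) and Theorem 1 that the two spaces in Theorem 3 have the same dimension. So it suffices to show that the pairing is well defined and has no left kernel.

Write $\beta=b+r$ with $0<b\le1$ and $r\in\mathbf N$, and put $q=n-r\ge0$. Then $\alpha=1-b+q$. Let $g\in(I^{>\alpha})_{k-n-1}$. By (1.3.2), $g\tau^q$ is a section of $G^{>1-b}$ outside $\Sigma_0$. By Proposition 4.2, the forms
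$$g\tau^qu\,dx\wedge d\tau\qquad(u\in G^b)$$
are sections of $\omega_\Sigma$ outside $\Sigma_0$. By the same proposition and (4.4.1), they all belong to $\omega_\Sigma$ if and only if $g\in JI^{>\alpha-1}$.

If $\mathrm{Hess}=0$, then $\Sigma_0$ has codimension at least $2$, so these forms always belong to $\omega_\Sigma$. Both spaces then vanish, and the sum defining the pairing is empty.

Assume $\mathrm{Hess}\neq0$, and define
$$\rho:G^b\to\mathbf C[y],\qquad\rho(u)=\mathrm{Res}(g\tau^qu\,dx\wedge d\tau).$$
This map is $\mathbf C[y]$-linear. By (4.3)(c), it vanishes if and only if $g\in JI^{>\alpha-1}$. Take $u=g'\tau^j$ with $g'\in(\widetilde V^{b+j}R)_e$. By (4.3)(a,b), $\rho(u)$ has degree $j-r$, and it vanishes unless
$$e+n+1=(b+j)d+r-j.\tag{4.4.2}$$
In particular $\rho(u)=0$ for $j<r$.

For $j=r$, condition (4.4.2) says that $e=k'-n-1$. By (2.5)(a), $g'$ then runs through $(I^\beta)_{k'-n-1}$, and $\rho(u)=-\langle g,g'\rangle$ is a constant. Suppose that $g'\in JI^{\beta-1}$. If $r=0$, then $e<d-1$, so $g'=0$. If $r>0$, then $u\in\sum_i y_iG^b$ by (2.5)(a), and $\rho(u)=0$ by the case $j=r-1$. So the pairing is well defined.

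For $j>r$, condition (4.4.2) and (2.5)(c) give $u\in\sum_i y_iG^b$. Hence, if $\langle g,g'\rangle=0$ for all $g'$, induction on $j$ shows that $\rho=0$. Then $g\in JI^{>\alpha-1}$, as required. ∎

**4.5. Remarks.** (i) Take $f=x_0x_1x_2$, $k=6$ and $k'=3$. The two spaces in Theorem 3 are spanned by $f$ and $1$. We have $\mathrm{Hess}=2f$, and $\nabla f$ has degree $2$, so $\langle f,1\rangle=1$. Here $J^{\rm sat}/J=0$.

(ii) The isomorphism (0.3) is defined by transposing Theorem 1. For smooth $Y$, Carlson and Griffiths [1] also identified the residue pairing with the intersection form, up to constants. We do not prove the analogous identification on the lowest weight part in the singular case.

## 5. Kodaira-Spencer map

**5.1.** Let $S$ be a smooth affine curve with a coordinate $z$ vanishing only at $o\in S$. Let $\mathbf f\in R_d\otimes\mathcal O(S)$ be a family of nonzero polynomials with value $f$ at $o$, and put $\dot f=\partial_z\mathbf f|_o$.

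As in [4, 4.2], we call the family *equisingular* if it has a simultaneous embedded resolution. By this we mean a proper morphism $\widetilde X\to X\times S$ which is an isomorphism over $\{\mathbf f\ne0\}$, such that $\widetilde X$ is smooth over $S$ and the inverse image of $\{\mathbf f=0\}$ is a normal crossing divisor whose strata are smooth over $S$.

**5.2. Lemma.** *For an equisingular family and $a>0$, restriction to $z=0$ maps $F_qV^aB_{\mathbf f}$ onto $F_qV^aB$.*

*Proof.* Let $\Lambda\subset T^*(Z\times S)$ be the characteristic variety of $\psi_{\mathbf f}\mathbf Q$. The total space of the pull-back of $\mathcal O_X(-1)$ to $\widetilde X$ is an embedded resolution $\pi$ of $\{\mathbf f=0\}\subset Z\times S$, and its strata are smooth over $S$. Since $\psi_{\mathbf f}\mathbf Q=R\pi_*\psi_{\mathbf f\circ\pi}\mathbf Q$, the estimate [8, 5.4.4] shows that $\Lambda$ contains no nonzero multiple of $dz$. The components of $\Lambda$ are conormal varieties, so none lies in $\{z=0\}$.

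Define $\mathbf L^a$ and $\mathbf G^a$ for $\mathbf f$ as in (1.3). As in (1.4), the module $\mathbf G^a/\mathbf f\mathbf G^a$ is Cohen-Macaulay with support $\Lambda$. So $z$ is a nonzerodivisor on it. Since $\mathbf G^a$ is torsion-free, $\mathbf f$ is then a nonzerodivisor on
$$\mathbf G^a/z\mathbf G^a=\mathrm{Gr}^F(\mathbf L^a/z\mathbf L^a).$$
Hence restriction embeds $\mathbf L^a/z\mathbf L^a$ strictly into $L$. The images exhaust $L$ and satisfy (1.3.1).

The condition on $\Lambda$ also shows that the symbol of $\partial_z$ is nilpotent on $\mathbf G^a/(\mathbf f,z,\xi_0,\dots,\xi_n)\mathbf G^a$. So this module is finite over $R$. By the graded Nakayama lemma, $\mathbf G^a/z\mathbf G^a$ is finite over $\mathbf C[x,\xi]$. The images above are therefore finitely generated over $D$, and they are the $L^a$ by (1.3). The strictness of the embedding gives the lemma. ∎

**5.3. Proof of Theorem 4.** Write $\alpha=a+q$ as in (2.6). Let $g\in\widetilde V^\alpha R$ be homogeneous. By Lemma 5.2, there is a homogeneous element
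$$u=\sum_{j=0}^qg_j\partial_t^j\in V^aB_{\mathbf f}\quad\text{with}\quad g_q|_o=g.$$
Then $(\partial_zu)|_o$ lies in $F_{q+1}V^aB$, and its coefficient of $\partial_t^{q+1}$ is $-\dot fg$ by (1.1.1). So $\dot f\,\widetilde V^\alpha R\subset\widetilde V^{\alpha+1}R$. Saturating, we get $\dot fI^\alpha\subset I^{\alpha+1}$.

Now let $\deg g=k-n-1$, and put
$$\Phi(u)=\sum_jc_j\,g_j\,\mathbf f^{-a-j}\eta_0.$$
By (2.6.1), and Lemma 5.2 applied at each point of $S$, the form $\Phi(u)/c_q$ defines a section of $F^p$ whose value at $o$ represents $g$. The Gauss-Manin connection acts on it by differentiation with respect to $z$. Since $c_{j+1}=(a+j)c_j$, formula (1.1.1) gives $\partial_z\Phi(u)=\Phi(\partial_zu)$. Thus
$$\partial_z\bigl(\Phi(u)/c_q\bigr)=\alpha\,\Phi(\partial_zu)/c_{q+1}.$$
By (2.6.1) for $k+d$, the right-hand side represents $-\alpha\dot fg$ at $o$. ∎

## References

[1] J. Carlson and P. Griffiths, Infinitesimal variations of Hodge structure and the global Torelli problem, in Journées de géométrie algébrique d'Angers, Sijthoff-Noordhoff, 1980, pp. 51–76.

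[2] Q. Chen and B. Dirks, On $V$-filtration, Hodge filtration and Fourier transform, Selecta Math. 29 (2023); arXiv:2111.04622.

[3] Q. Chen, B. Dirks and M. Saito, Verdier specialization and restrictions of Hodge modules, arXiv:2304.13644.

[4] A. Dimca and M. Saito, A generalization of Griffiths' theorem on rational integrals, Duke Math. J. 135 (2006), 303–326.

[5] A. Dimca and M. Saito, Generalization of theorems of Griffiths and Steenbrink to hypersurfaces with ordinary double points, Bull. Math. Soc. Sci. Math. Roumanie 60 (2017); arXiv:1403.4563.

[6] A. Dimca, M. Saito and L. Wotzlaw, A generalization of Griffiths theorem on rational integrals, II, Michigan Math. J. 58 (2009), 603–625.

[7] P. Griffiths, On the periods of certain rational integrals I, II, Ann. Math. 90 (1969), 460–541.

[8] M. Kashiwara and P. Schapira, Sheaves on Manifolds, Springer, 1990.

[9] H. Kim and A. Tenie, Generic Torelli for one-nodal hypersurfaces, arXiv:2612.27448.

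[10] J. Lipman, Dualizing sheaves, differentials and residues on algebraic varieties, Astérisque 117 (1984).

[11] M. Mustaţă and M. Popa, Hodge ideals, Mem. Amer. Math. Soc. 262 (2019), no. 1268.

[12] M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988), 849–995.

[13] M. Saito, Duality for vanishing cycle functors, Publ. RIMS 25 (1989), 889–921.

[14] M. Saito, Mixed Hodge modules, Publ. RIMS 26 (1990), 221–333.

[15] M. Saito, On microlocal $b$-function, Bull. Soc. Math. France 122 (1994), 163–184.

[16] M. Saito, Multiplier ideals, $b$-function, and spectrum of a hypersurface singularity, Compos. Math. 143 (2007), 1050–1068.

[17] M. Saito, Hodge ideals and microlocal $V$-filtration, arXiv:1612.08667.

[18] C. Schnell and R. Yang, Higher multiplier ideals, arXiv:2309.16763.

[19] E. Sernesi, The local cohomology of the Jacobian ring, Doc. Math. 19 (2014), 541–565.

[20] J.-P. Serre, Algebraic Groups and Class Fields, Springer, 1988.

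[21] J. H. M. Steenbrink, Intersection form for quasi-homogeneous singularities, Compos. Math. 34 (1977), 211–223.

[22] D. van Straten and T. Warmt, Gorenstein-duality for one-dimensional almost complete intersections – with an application to non-isolated real singularities, arXiv:1104.3070.
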